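# Sharp dimension-free stability and an inverse theorem for the entropy power inequality

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the deficit in the entropy power inequality controls the squared Hellinger distance to the Gaussian extremizers. The constant is universal, the exponent and the dependence on the weights are optimal, and the only assumption is finite entropy. This follows from an inverse theorem valid for deficits of any size: modulo a subspace of dimension linear in the deficit, both summands are close to a common Gaussian. For small deficits we determine the deficit up to universal factors. We also answer a question of Eldan, Lehec and Shenfeld on the logarithmic Sobolev inequality.

## 1. Introduction

Let $X,Y$ be independent random vectors in $\mathbb R^d$ with densities $f_X,f_Y$ and finite differential entropies, and let $0<\lambda<1$. The entropy power inequality (EPI) of Shannon and Stam states that
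$$\delta_\lambda(X,Y):=h(\sqrt\lambda X+\sqrt{1-\lambda}\,Y)-\lambda h(X)-(1-\lambda)h(Y)\ge0 .$$
Equality holds exactly for Gaussians with the same covariance [11, Theorem 1.3]. We write
$$\delta=\delta_{1/2},\qquad \kappa=\frac{\delta_\lambda(X,Y)}{\min(\lambda,1-\lambda)} .$$
The letters $Z,Z',Z''$ denote standard Gaussian vectors, independent of each other and of $X,Y$. The Gaussian law $\gamma_{m,\Sigma}$ has density $\phi_{m,\Sigma}$. We omit $\Sigma$ when it is the identity, and set $\gamma=\gamma_0$. Relative entropy, Shannon entropy and mutual information are denoted by $D$, $H$ and $I(\cdot\,;\cdot)$.

### Previous results

Quantitative stability of the EPI has been proved under a Poincaré inequality [3, 18] or log-concavity [4, 9, 15]; see [12] for recent developments. Courtade, Fathi and Pananjady [9] showed, using Gaussian mixtures, that stability fails in general in the Wasserstein distance $W_2$ and in relative entropy.

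Qualitative results go back to Carlen and Soffer [7]. For general laws the best result is due to El Fartass, Gavalakis and Kontoyiannis [11]: in fixed dimension, $\delta(X_n,Y_n)\to0$ forces the $L^1$ distance to the extremizers to tend to zero. Their proof uses Christ's theorem [8] on Young's inequality and gives no rate. Ammari [1] recently proved sharp stability for extremizable Brascamp–Lieb inequalities. His constants depend on the dimensions and exponents, and the EPI arises only in a degenerate limit. To my knowledge, no rate for the EPI was known for general laws, even when $d=1$.

The authors of [11] also consider a continuous analogue of Marton's conjecture [16], for the Ruzsa distance $d_R(X,-Y)=\frac d2\log2+\delta(X,Y)$. They show that the obvious analogue is false. They prove a version for i.i.d. vectors whose deficit is below an unspecified threshold depending on $d$.

### New results

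**Theorem 1 (sharp stability).** In every dimension,
$$\inf_{m,m',\ \Sigma\succ0}\Big\{\big\|\sqrt{f_X}-\sqrt{\phi_{m,\Sigma}}\big\|_2^2+\big\|\sqrt{f_Y}-\sqrt{\phi_{m',\Sigma}}\big\|_2^2\Big\}\le 30000\,\kappa .$$

Since $\|f-\phi\|_1\le2\|\sqrt f-\sqrt\phi\|_2$, the $L^1$ distance to the extremizers is $O(\sqrt\kappa)$.

**Theorem 2 (inverse theorem).** If $\kappa<\infty$, there is a linear surjection $\pi:\mathbb R^d\to\mathbb R^n$ such that
$$d-n\le128\,\kappa,\qquad \delta(\pi X,Z)+\delta(\pi Y,Z)\le300\,\kappa .$$
(Deficits are zero if $n=0$.) In particular, if $\kappa<1/128$, there is a Gaussian $G$ in $\mathbb R^d$ with $\delta(X,G)+\delta(Y,G)\le300\kappa$.

Thus the continuous analogue of Marton's conjecture holds after removing $O(\kappa)$ dimensions, and it holds for the excess of the Ruzsa distance over its minimum.

To describe what a bound on $\delta(X,Z)$ means, define
$$\Theta_\Sigma(X)=\inf_M\Big\{I(X;M)+\mathbb E\,D\big(P_{X|M}\,\|\,\gamma_{M,\Sigma}\big)\Big\},$$
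where $M$ ranges over random vectors coupled with $X$. This is the relative entropy to a Gaussian with a random centre, plus the information that the centre carries about $X$.

**Theorem 3 (structure).** Let $\varepsilon=\delta(X,Z)<\infty$. Then:

(a) $\varepsilon\le\Theta_{\mathrm{Id}}(X)\le100\,\varepsilon$.

(b) $\sup_m\int\sqrt{f_X\phi_m}\ge e^{-50\varepsilon}$.

(c) There is a discrete law $p$ with $H(p)+W_2^2(P_X,p*\gamma)\le C\varepsilon$, where $C$ is universal.

By Theorems 2 and 3(c), Gaussian mixtures are the only obstruction to $W_2$ stability. Part (a) identifies the distance that the deficit measures.

**Corollary 4.** If $\delta(X,Y)<1/256$, then
$$\delta(X,Y)\le\inf_{\Sigma\succ0}\{\Theta_\Sigma(X)+\Theta_\Sigma(Y)\}\le60000\,\delta(X,Y).$$

For a law $\mu$ with finite Fisher information $\mathcal I(\mu|\gamma)$ relative to $\gamma$, let $\delta_{LS}(\mu)=\frac12\mathcal I(\mu|\gamma)-D(\mu\|\gamma)$.

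**Corollary 5.** There is a discrete law $p$ with $H(p)+W_2^2(\mu,p*\gamma)\le C\,\delta_{LS}(\mu)$, where $C$ is universal. Moreover $\sup_m\int\sqrt{d\mu\,d\gamma_m}\ge e^{-25\delta_{LS}(\mu)}$.

The first assertion answers Question 7 of Eldan, Lehec and Shenfeld [14]. They had proved $W_2^3(\mu,\nu*\gamma)\le15\sqrt d\,\delta_{LS}(\mu)$ for some $\nu$, with no entropy bound. The second assertion contains, up to the constant, the dimension-free log-Sobolev stability theorem of [10] for nonnegative functions, and it remains informative for large deficits.

Theorem 2 also contains the weak polynomial Freiman–Ruzsa theorem of [16, 17]; see Section 7. It says nothing about the structure inside the fibres of $\pi$, so it does not give the full conjecture over $\mathbb Z$. The numerical constants have not been optimized.

### Method

We add Gaussian noise to $X$ and $Y$ and then condition on $X$ and $Y$. The remaining randomness is exactly Gaussian, so a Hermite expansion bounds the Fisher information deficit with no loss in the dimension (Section 3). A variational argument then selects the covariance (Section 4).

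Hermite expansions of this kind go back to Brown [6] and Barron [5]. The comparison of two independent Hessian processes is inspired by Eldan and Mikulincer [15]. The decomposition by a noisy gradient in Section 6 is in the spirit of Eldan [13] and Austin [2].

## 2. Preliminaries

In matrix expressions a scalar stands for that multiple of the identity. For matrices, $\|\cdot\|$ is the Hilbert–Schmidt norm.

For $Q\succ0$ let $X_Q=X+Q^{1/2}Z$. It has density $p_Q$, score $\rho_Q=\nabla\log p_Q$, and Fisher matrix $J_Q=\mathbb E\,\rho_Q(X_Q)\rho_Q(X_Q)^T$. We use the subscript $t$ when $Q=t\,\mathrm{Id}$, and superscripts to indicate the underlying vector. If $X_{t+\tau}=X_t+\sqrt\tau Z'$, the standard convolution identities are
$$\rho_{t+\tau}(X_{t+\tau})=\mathbb E[\rho_t(X_t)\mid X_{t+\tau}]=-\tau^{-1/2}\,\mathbb E[Z'\mid X_{t+\tau}]. \tag{1}$$
The last expression is also valid for $t=0$. It gives $0\preceq J_t\preceq1/t$.

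**Finiteness.** Call a vector $X$ with a density *admissible* if $h(X)$ and $h(X+Z)$ are finite. Equivalently, $I(X;X+Z)$ and $I(Z;X+Z)$ are finite. We use the following facts from [11, Lemma 2.1 and Theorems 1.1, 1.2]. Suppose $h(X)$, $h(Y)$ and $h(X+Y)$ are finite for some independent $Y$. Then $h(X_Q)$ is finite for every $Q$, the function $t\mapsto h(X_t)$ is continuous on $[0,\infty)$, and its derivative is $\frac12\operatorname{tr}J_t$ for $t>0$.

Together with data processing, these facts show that surjective linear images of admissible vectors are admissible. They also show that if $\kappa<\infty$, then $X$, $Y$ and
$$S=\sqrt\lambda X+\sqrt{1-\lambda}\,Y$$
are admissible. For admissible $X$,
$$I(X;X_t)\to0\quad\text{as }t\to\infty. \tag{2}$$
Indeed, conditioning on whether $\Omega=\{|X|\le R\}$ occurs gives, for $t\ge1$,
$$I(X;X_t)\le H(1_\Omega)+\frac{R^2}{2t}+\mathbb E\big[D(P_{X_1|X}\|P_{X_1})1_{\Omega^c}\big].$$
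Let $t\to\infty$ and then $R\to\infty$.

**Heat flow calculus.** Each ratio $(\partial^\alpha p_Q/p_Q)(X_Q)$ is a conditional expectation of a polynomial in $Z$. Its moments are therefore bounded independently of the law of $X$, locally uniformly in $Q$. By uniform integrability, expectations of polynomials in these ratios are continuous in $Q$ and under truncation of $X$.

Put $\Gamma_t=\nabla^2\log p_t(X_t)$. The classical identities
$$\mathbb E\,\Gamma_t=-J_t,\qquad J_t'=-\mathbb E\,\Gamma_t^2$$
thus extend from compactly supported $X$ to every $X$. For admissible $X$, the function $Q\mapsto h(X_Q)$ is $C^1$ with gradient $\frac12J_Q$. To see this, apply the derivative formula above in each positive definite direction and use the continuity of $J_Q$.

Define
$$A_t=\mathbb E(\Gamma_t+J_t)^2=-J_t'-J_t^2\succeq0,\qquad B_{t,s}=J_t-J_s\big(1-(s-t)J_s\big)^{-1}\quad(s\ge t>0).$$
With $K=(1-(s-t)J_s)^{-1}\succeq1$, differentiation gives $\partial_sB_{t,s}=KA_sK$. Hence
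$$B_{t,s}\succeq0,\qquad \operatorname{tr}B_{t,s}\ge\int_t^s\operatorname{tr}A_u\,du. \tag{3}$$
For all $v,w\in\mathbb R^d$ we also have
$$\mathbb E\operatorname{Var}\big(v\cdot\rho_1(X_1)+\sqrt\tau\,w\cdot Z'\ \big|\ X_1+\sqrt\tau Z'\big)\ge v^TB_{1,1+\tau}\,v. \tag{4}$$
Indeed, by (1) the left side equals $v^TJ_1v+\tau|w|^2-(v-\tau w)^TJ_{1+\tau}(v-\tau w)$. This is a strictly convex quadratic in $w$, and its minimum is the right side.

Finally, with $\Gamma^X_t$ and $\Gamma_t^Y$ independent, put
$$\mathcal A(X)=\int_0^\infty t\operatorname{tr}A_t^X\,dt,\qquad \mathcal R(X,Y)=\int_0^\infty t\,\mathbb E\|\Gamma^X_t-\Gamma^Y_t\|^2dt.$$
By Minkowski's inequality, $\sqrt{\mathcal R}$ satisfies the triangle inequality. By independence,
$$\mathcal R(X,Y)=\mathcal A(X)+\mathcal A(Y)+\int_0^\infty t\,\|J^X_t-J^Y_t\|^2dt. \tag{5}$$

## 3. The deficit controls the Hessians

**Lemma 6.** Let $\omega,\omega',Z,Z'$ be independent. Let $a=a(\omega,Z)$, $b=b(\omega',Z')$ and $r=r(\omega,\omega',Z+Z')$ be real and square integrable. Put $\alpha=\mathbb E[aZ]$ and $\beta=\mathbb E[bZ']$, and define $\xi,\zeta$ by
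$$a=\mathbb E[a|\omega]+\alpha\cdot Z+\xi,\qquad b=\mathbb E[b|\omega']+\beta\cdot Z'+\zeta .$$
Then $\mathbb E\xi^2+\mathbb E\zeta^2+|\alpha-\beta|^2\le2\,\mathbb E(a+b-r)^2$.

*Proof.* Fix $\omega,\omega'$. Let $a_k,b_k\in L^2(\gamma)$ be the Hermite components of degree $k$, and let $G=(Z+Z')/\sqrt2$. Mehler's formula gives
$$\mathbb E[a_k(Z)+b_k(Z')\mid G]=2^{-k/2}(a_k+b_k)(G).$$
So the conditional mean square of $a+b-r$ is at least
$$\sum_{k\ge1}\big(\|a_k\|_2^2+\|b_k\|_2^2-2^{-k}\|a_k+b_k\|_2^2\big)\ge\tfrac12\|a_1-b_1\|_2^2+\tfrac12\sum_{k\ge2}\big(\|a_k\|_2^2+\|b_k\|_2^2\big).$$
Identify the linear functions $a_1,b_1$ with vectors. As functions of $\omega,\omega'$ they are independent, with means $\alpha,\beta$. Therefore
$$\mathbb E|a_1-b_1|^2=\mathbb E|a_1-\alpha|^2+\mathbb E|b_1-\beta|^2+|\alpha-\beta|^2 .$$
Averaging over $\omega,\omega'$ proves the lemma. ∎

From now on assume $\kappa<\infty$. Exchanging $X$ and $Y$ if necessary, assume also $\lambda\le\frac12$. Put $\sigma=\lambda/(1-\lambda)\le1$ and
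$$F_Q=J^X_Q+\sigma^{-1}J^Y_Q-\lambda^{-1}J^S_Q,\qquad \kappa(Q)=\lambda^{-1}\delta_\lambda(X_Q,Y_Q),$$
where the two noises are independent. Then $\nabla\kappa(Q)=-\frac12F_Q$. We have $F_Q\succeq0$ by Stam's inequality, which also follows from (9) below. The EPI and continuity at zero noise give
$$0\le\kappa(Q)\le\kappa,\qquad \int_0^\infty\operatorname{tr}F_t\,dt\le2\kappa. \tag{6}$$

**Proposition 7.** For every $t>0$,
$$B^X_{t,2t}\preceq6F_t, \tag{7}$$
$$B^X_{t,2t}+\sigma^{-1}B^Y_{t,(1+\sigma)t}+2t\,(J^X_t-J^Y_t)^2\preceq8F_t. \tag{8}$$
Consequently $\mathcal R(X,Y)\le32\kappa$.

*Proof.* By scaling, take $t=1$. Set
$$\omega=X,\qquad \omega'=Y+\sqrt{1-\sigma}\,Z'',\qquad X_1=\omega+Z,\qquad Y_1=\omega'+\sqrt\sigma Z'.$$
Then $S_1=\sqrt\lambda\,(X_1+Y_1/\sqrt\sigma)$ is a function of $\omega,\omega',Z+Z'$. Fix $v\in\mathbb R^d$ and let
$$a=v\cdot\rho_1^X(X_1),\qquad b=\sigma^{-1/2}\,v\cdot\rho_1^Y(Y_1),\qquad r=\lambda^{-1/2}\,v\cdot\rho_1^S(S_1).$$
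The convolution identity for scores gives $\mathbb E[a|S_1]=\lambda r$ and $\mathbb E[b|S_1]=(1-\lambda)r$. Since $a,b$ are independent and centred,
$$\epsilon^2:=\mathbb E(a+b-r)^2=v^TF_1v. \tag{9}$$
Gaussian integration by parts gives $\alpha=-J_1^Xv$ and $\beta=-J_1^Yv$. So Lemma 6 yields
$$\|\xi\|_2^2+\|\zeta\|_2^2+|(J_1^X-J_1^Y)v|^2\le2\epsilon^2. \tag{10}$$

Now write
$$a+\beta\cdot Z'=(a+b-r)-\zeta+\big(r-\mathbb E[b|\omega']\big).$$
The last bracket is a function of $X_1+Z'$ and $\omega'$, and $\omega'$ is independent of $(X_1,Z')$. Hence (4), with $\tau=1$, gives
$$v^TB^X_{1,2}v\le(\epsilon+\|\zeta\|_2)^2.$$
Similarly,
$$b+\alpha\cdot Z=(a+b-r)-\xi+\big(r-\mathbb E[a|\omega]\big),$$
where the last bracket is a function of $Y_1+\sqrt\sigma Z$ and $\omega$. Multiply by $\sqrt\sigma$ and apply (4) to $Y$ with $\tau=\sigma$. This gives
$$\sigma^{-1}v^TB^Y_{1,1+\sigma}v\le(\epsilon+\|\xi\|_2)^2 .$$
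These two bounds and (10) give (8). They also give (7), since $(1+\sqrt2)^2<6$.

Take traces in (8) and integrate over $t$. By (3), Fubini's theorem and (6),
$$\tfrac12\mathcal A(X)+\tfrac1{1+\sigma}\mathcal A(Y)+2\int_0^\infty t\,\|J_t^X-J_t^Y\|^2dt\le16\kappa .$$
The last assertion follows from (5). ∎

Since $\kappa$ is invariant under invertible linear maps, Proposition 7 holds in every system of linear coordinates.

## 4. Choosing the covariance

The covariance of $X$ may be infinite, or dominated by rare events. We select the approximating covariance variationally. Put
$$\iota(Q)=I(X;X_Q)=h(X_Q)-\tfrac12\log\det(2\pi eQ),\qquad j(Q)=Q^{1/2}J^X_QQ^{1/2}\preceq1 .$$
Then $2Q^{1/2}\,\nabla\iota(Q)\,Q^{1/2}=j(Q)-1$. If $X$ is Gaussian with covariance $Q$, then $j(Q)=\frac12$ and $\iota(Q)=\frac d2\log2$.

**Proposition 8.** If $\kappa>0$, there is $Q\succ0$ with $j(Q)\preceq\frac12$ and $\iota(Q)\le\frac d2\log2+19\kappa$.

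*Proof.* Let $\psi=\inf\{\iota(Q)-\frac d2\log2:\ j(Q)\preceq\frac12\}$. We show that $\psi\le18\kappa$.

*Step 1: a lower bound on $\iota$.* We claim that if $j(Q)\preceq\theta$ with $0<\theta<1$, then
$$\iota(Q)\ge\tfrac d2\log\tfrac1\theta,\qquad\text{and}\qquad \iota(Q)\ge\tfrac d2\log\tfrac1\theta+\psi\quad\text{if }\theta\le\tfrac12 . \tag{11}$$
Choose coordinates with $Q=\mathrm{Id}$. For $s\ge1$, the inequality $B_{1,s}\succeq0$ gives
$$sJ_s\preceq\theta_s:=\frac{s\theta}{1+(s-1)\theta}.$$
Hence
$$\iota(Q)-\iota(sQ)=\tfrac12\int_1^s\operatorname{tr}(u^{-1}-J_u)\,du\ge\tfrac d2\log(\theta_s/\theta).$$
For the first bound in (11), use $\iota\ge0$ and let $s\to\infty$. For the second, choose $s$ with $\theta_s=\frac12$.

*Step 2: a family of minimizers.* Fix $\eta>0$. For $1<a\le2$ let
$$\Phi_a(Q)=a\,\iota(2Q)-\iota(Q)-6\kappa(Q)+\eta\operatorname{tr}Q .$$
Since $h(X_{2Q})\ge h(X_Q)$, we have $\iota(Q)-\iota(2Q)\le\frac d2\log2$. With (6) this gives
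$$\Phi_a(Q)\ge(a-1)\,\iota(2Q)+\eta\operatorname{tr}Q-\tfrac d2\log2-6\kappa. \tag{12}$$
Also $\iota(2Q)\ge\max\{0,\ h(X)-\frac12\log\det(4\pi eQ)\}$. Thus on a sublevel set of $\Phi_a$ the trace is bounded above and the determinant is bounded away from zero. So $\Phi_a$ attains its minimum $m(a)$ at some $Q_a\succ0$.

Write $Q=Q_a$ and $u=j(2Q)$. In coordinates where $Q$ is the identity, (7) reads
$$j(Q)-u(2-u)^{-1}\preceq6Q^{1/2}F_QQ^{1/2}.$$
The first-order condition for the minimum therefore gives
$$\begin{aligned}0&=a(u-1)-(j(Q)-1)+6Q^{1/2}F_QQ^{1/2}+2\eta Q\\&\succ a(u-1)+1-u(2-u)^{-1}\\&=(1-u)\big(2(2-u)^{-1}-a\big).\end{aligned}$$
The eigenvalues of $u$ lie in $[0,1]$, so
$$j(2Q_a)\preceq2-2/a. \tag{13}$$

*Step 3: integration in $a$.* The function $m$ is a minimum of nondecreasing affine functions of $a$. It is therefore concave and nondecreasing, and $m'(a)=\iota(2Q_a)$ wherever it is differentiable. Note that $2-2/a\le\frac12$ for $a\le\frac43$. By (11) and (13),
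$$m(2)-m(1+)\ge\frac d2\int_1^2\log\frac a{2(a-1)}\,da+\frac\psi3=\frac d2\log2+\frac\psi3 .$$
By (12), $m(1+)\ge-\frac d2\log2-6\kappa$. Hence, for every $t>0$,
$$\psi/3\le6\kappa+m(2)\le6\kappa+2\iota(2t\,\mathrm{Id})+\eta td .$$
Let $\eta\to0$, and then let $t\to\infty$ using (2). ∎

## 5. Proof of Theorem 2

We first compare $\mathcal R$ with the deficit when one summand is Gaussian. For admissible $X$ and $0\le s\le1$, let
$$g(s)=h(\sqrt{1-s}\,X+\sqrt s\,Z)-h(Z),\qquad k(s)=g(s)-(1-s)g(0).$$
By Section 2, $k$ is continuous on $[0,1]$ and vanishes at both endpoints. Also $k(\frac12)=\delta(X,Z)$. With $t=s/(1-s)$, differentiation gives
$$g'(s)=\tfrac12(1+t)\big((1+t)\operatorname{tr}J_t-d\big),\qquad \chi(s):=-g''(s)=\tfrac12(1+t)^2\,\mathbb E\|1+(1+t)\Gamma_t\|^2. \tag{14}$$
So $k$ is concave, and Green's formula on $[0,1]$ gives
$$k(s)=(1-s)\int_0^su\,\chi(u)\,du+s\int_s^1(1-u)\chi(u)\,du. \tag{15}$$
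In particular,
$$2\delta(X,Z)=\int_0^1\min(u,1-u)\,\chi(u)\,du. \tag{16}$$
Since $\Gamma_t^Z=-1/(1+t)$, changing variables gives $\mathcal R(X,Z)=2\int_0^1u(1-u)\chi(u)\,du$. Therefore
$$2\delta(X,Z)\le\mathcal R(X,Z)\le4\delta(X,Z). \tag{17}$$

We now prove Theorem 2. If $\kappa=0$, it follows from the equality case of the EPI. Otherwise choose coordinates in which the matrix $Q$ of Proposition 8 is the identity.

*The subspace.* The matrix $\mathbf A=\int_0^\infty tA_t^X\,dt$ has trace at most $32\kappa$, by Proposition 7 and (5). Let $V$ be spanned by its eigenvectors with eigenvalue greater than $\frac14$. Then $\dim V\le128\kappa$. Let $\pi$ be the orthogonal projection onto $V^\perp\cong\mathbb R^n$. We may assume $n\ge1$. Bars denote quantities associated with $\bar X=\pi X$ and $\bar Y=\pi Y$.

Projection does not increase the deficit. Indeed, let the superscript $V$ denote the component in $V$. The conditional EPI gives
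$$h(S^V|\pi S)\ge h(S^V|\bar X,\bar Y)\ge\lambda h(X^V|\bar X)+(1-\lambda)h(Y^V|\bar Y).$$
By the chain rule, $\delta_\lambda(\bar X,\bar Y)\le\delta_\lambda(X,Y)$. Hence
$$\mathcal A(\bar X)\le\mathcal R(\bar X,\bar Y)\le32\kappa. \tag{18}$$

*Small scales.* We have
$$(tJ_t)'=J_t(1-tJ_t)-tA_t\succeq-tA_t .$$
So $tJ^X_t\preceq\frac12+\mathbf A$ for $t\le1$. The score of a projection is the conditional expectation of the projected score, so $\bar J_t\preceq\pi J^X_t\pi^T$. Thus $\bar J_1\preceq\frac12$, and $t\bar J_t\preceq\frac34$ for $t\le1$. For such $t$,
$$-\frac d{dt}\log\det(1-t\bar J_t)=\operatorname{tr}\bar J_t-t\operatorname{tr}\big[(1-t\bar J_t)^{-1}\bar A_t\big]\ge\operatorname{tr}\bar J_t-4t\operatorname{tr}\bar A_t .$$
The function $-\log\det(1-t\bar J_t)$ is nonnegative, and it is at most $n\log2$ at $t=1$. Integrating over $(0,1]$ and using (18),
$$h(\bar X+Z)-h(\bar X)\le\tfrac n2\log2+64\kappa. \tag{19}$$

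*Large scales.* By data processing and Proposition 8,
$$h(\bar X+Z)-h(Z)=I(\bar X;\bar X+Z)\le\tfrac d2\log2+19\kappa\le\tfrac n2\log2+64\kappa. \tag{20}$$
The last step uses $d-n\le128\kappa$ and $64\log2+19<64$.

Averaging (19) and (20) gives $\delta(\bar X,Z)\le64\kappa$. By (17), (18) and the triangle inequality,
$$2\delta(\bar Y,Z)\le\mathcal R(\bar Y,Z)\le\big(\sqrt{32\kappa}+\sqrt{256\kappa}\big)^2\le470\kappa .$$
So the two deficits sum to at most $299\kappa$. ∎

## 6. Proof of Theorem 3

We use two classical inequalities. The first is Talagrand's inequality [21], $W_2^2(\mu,\gamma_m)\le2D(\mu\|\gamma_m)$. The second is the logarithmic Sobolev inequality [20], $D(\mu\|\gamma_m)\le\frac12\mathcal I(\mu|\gamma_m)$. For a vector $T$ with finite Fisher matrix $J(T)$, its Euclidean form is
$$\tfrac12\big(\operatorname{tr}J(T)-d\big)+h(T)-h(Z)\ge0. \tag{21}$$

### The upper bound in (a)

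*Step 1: choice of a smoothing time.* Keep the notation of Section 5. Define the following functions, whose integral forms come from (15):
$$\ell(s)=g(s)+(1-s)g'(s)=\int_s^1(1-u)\chi(u)\,du,$$
$$\ell_0(s)=g(s)-g(0)-sg'(s)=\int_0^su\,\chi(u)\,du,\qquad b(s)=(1-s)^2\chi(s).$$
By Fubini's theorem, $\int_0^{1/2}s(\ell+b)\,ds$ is the integral of $\chi(u)$ against a weight. The weight is $u(1-u)(1-u/2)$ for $u<\frac12$ and $(1-u)/8$ for $u>\frac12$. So this integral is at most $2\varepsilon$, by (16). Since $\int_0^{1/2}s\,ds=\frac18$, we can fix $s\in(0,\frac12)$ at which
$$\ell+b\le16\varepsilon,\qquad \ell_0\le2\varepsilon. \tag{22}$$
The second bound holds for every $s\le\frac12$, again by (16).

*Step 2: choice of the centre.* Let $T=\sqrt{1-s}\,X+\sqrt sZ$, with score $\rho$. Put
$$\varphi(x)=x+\rho(x),\qquad U=\varphi(T),\qquad O=U+Z',\qquad N=O-\mathbb E[Z'|O].$$
Thus $N$ is the posterior mean of $U$ given the noisy observation $O$. By (14), the left side of (21) equals $\ell$, and $\mathbb E\|\nabla\varphi(T)\|^2=2b$.

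By Bayes' formula, the score of the conditional law of $T$ given $O$ is
$$\rho(T)+\nabla\varphi(T)Z'. \tag{23}$$
Its mean square is $\operatorname{tr}J(T)+2b$. Apply (21) to these conditional laws and average. This gives
$$i:=I(T;O)=h(T)-h(T|O)\le\ell+b. \tag{24}$$
Also $i=h(O)-h(Z)$, and the score of $O$ is $-\mathbb E[Z'|O]$. Applying (21) to $O$ gives
$$\mathbb E|U-N|^2=d-\operatorname{tr}J(O)\le2i. \tag{25}$$
By (23), the score of $P_{T|O}$ relative to $\gamma_N$ is $U-N+\nabla\varphi(T)Z'$. The logarithmic Sobolev inequality and (25) now give
$$\mathbb E\,D(P_{T|O}\|\gamma_N)\le2i+2b. \tag{26}$$

*Step 3: removing the smoothing.* Put $M=N/\sqrt{1-s}$. If $X$ had law $\gamma_m$, then $T$ would have law $\gamma_{\sqrt{1-s}\,m}$. The law of $X$ given $T$ would then be Gaussian, with mean $\sqrt{1-s}\,T+sm$ and covariance $s\,\mathrm{Id}$. For the actual $X$ we have
$$\mathbb E[X|T]=\sqrt{1-s}\,T+\frac{sU}{\sqrt{1-s}},\qquad \mathbb E\big|X-\mathbb E[X|T]\big|^2=\frac{s\,(d-s\operatorname{tr}J(T))}{1-s},$$
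and $h(X|T)=h(X)+h(\sqrt sZ)-h(T)$. Substituting these formulas and using (14),
$$\mathbb E\,D\big(P_{X|T}\,\big\|\,\gamma_{\sqrt{1-s}\,T+sM,\ s\mathrm{Id}}\big)=\ell_0+\frac s{2(1-s)}\,\mathbb E|U-N|^2\le\ell_0+i. \tag{27}$$
The variables $X,T,O$ form a Markov chain. The chain rule for relative entropy and data processing, applied to (26) and (27), give
$$\mathbb E\,D(P_{X|O}\|\gamma_M)\le3i+2b+\ell_0 .$$
Also $I(X;O)\le i$. Since $M$ is a function of $O$, conditioning on $M$ instead of $O$ increases neither quantity. By (22) and (24),
$$I(X;M)+\mathbb E\,D(P_{X|M}\|\gamma_M)\le4i+2b+\ell_0\le98\varepsilon. \tag{28}$$

### The lower bound in (a)

We prove more generally that
$$\delta(X,Y)\le\Theta_\Sigma(X)+\Theta_\Sigma(Y). \tag{29}$$
Take $\Sigma=\mathrm{Id}$. Let $(X,M)$ and $(Y,M')$ be any two independent couplings of finite cost, and let $S=(X+Y)/\sqrt2$. Data processing gives
$$h(S)\le h(S|M,M')+I(X;M)+I(Y;M').$$
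Comparing each conditional law of $S$ with a Gaussian of the same mean and identity covariance,
$$h(S|M,M')\le\tfrac d2\log2\pi+\tfrac14\mathbb E|X-M|^2+\tfrac14\mathbb E|Y-M'|^2 .$$
Finally,
$$h(X)\ge h(X|M)=\tfrac d2\log2\pi+\tfrac12\mathbb E|X-M|^2-\mathbb E\,D(P_{X|M}\|\gamma_M),$$
and likewise for $Y$. These inequalities give (29). Taking $Y=Z$ completes (a).

### Part (b)

For any law $\nu$, Jensen's inequality gives
$$D(\nu\|P_X)+D(\nu\|\gamma_m)\ge-2\log\int\sqrt{f_X\phi_m}.$$
Take $\nu=P_{X|M=m}$ with $M$ as in (28), and average over $m$.

### Part (c)

We discretize the centre with a random codebook, as in one-shot source coding (compare [19]). The additive constant in such bounds has to be removed.

**Lemma 9.** Let $U,N$ be random vectors with $\Lambda=I(U;N)+\mathbb E|U-N|^2<\infty$. There is a discrete $\hat U$ with $H(\hat U)+\mathbb E|U-\hat U|^2\le110\Lambda$.

*Proof.* For a law $\nu$ put $c_\nu(u)=-\log\int e^{-|u-w|^2}d\nu(w)$. If $w_1,w_2,\dots$ are i.i.d. with law $\nu$, then for each $u$,
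$$\mathbb E\min_{j\ge1}\big\{|u-w_j|^2+\log(2j^2)\big\}\le2c_\nu(u)+\log8. \tag{30}$$
To see this, let $\nu_r=\nu\{w:|u-w|^2\le r\}$. Since $e^{-c_\nu(u)}=\int_0^\infty e^{-r}\nu_r\,dr$, some $r$ satisfies $\nu_r\ge\frac12e^{r/2-c_\nu(u)}$. The first index $j$ with $|u-w_j|^2\le r$ has $\mathbb E\log j\le\log(1/\nu_r)$. This gives (30).

Now let $\nu$ be the law of $N$. The Gibbs variational principle gives $\mathbb E\,c_\nu(U)\le\Lambda$. It suffices to find points $w_j$ and weights $p_j$ with $\sum p_j\le1$ and
$$\mathbb E\min_j\big\{|U-w_j|^2+\log(1/p_j)\big\}\le110\Lambda .$$
Indeed, the entropy of the minimizing index $j$ is at most $\mathbb E\log(1/p_j)$. If $\Lambda\ge1/50$, some realization of the points in (30) works.

Suppose $\Lambda<1/50$. Choose $u_0$ with $c_\nu(u_0)\le\Lambda$. Write $\nu=(1-q)\nu'+q\nu''$, where $\nu'$ and $\nu''$ are the conditional laws on the ball $|w-u_0|\le\frac12$ and on its complement. Then $e^{-\Lambda}\le1-q(1-e^{-1/4})$, so $q\le5\Lambda\le\frac1{10}$.

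Let $w_0$ be the mean of $\nu'$. Fix $u$, and put
$$c=c_\nu(u),\qquad x=c_{\nu'}(u),\qquad y=c_{\nu''}(u)+\log(1/q),$$
with $y=\infty$ if $q=0$. Hoeffding's lemma gives $x\ge\frac12|u-w_0|^2$. Moreover $e^{-c}\le e^{-x}+e^{-y}$ and $e^{-y}\le q$. If $c\ge1$, it follows that $\min(x,y)\le2c$. If $c<1$, then $e^{-x}\ge e^{-c}(1-eq)$, so $x\le c+4q$. In both cases $\min(x,y)\le2c+4q$.

Give $w_0$ the weight $1-q$. If $q>0$, draw $w_1,w_2,\dots$ from $\nu''$ and give them the weights $q/(2j^2)$. By (30) and $8\le1/q$, the expected minimum at $u$ is at most
$$\min(2x+2q,\,2y)\le4c+10q .$$
Its average over $U$ is at most $54\Lambda$, so again some realization works. ∎

Apply the lemma to the pair $U,N$ of Step 2. By (22), (24) and (25), $\Lambda\le3i\le48\varepsilon$. Let $p$ be the law of $\hat U/\sqrt{1-s}$. Then $H(p)=O(\varepsilon)$ and
$$W_2^2(P_M*\gamma,\,p*\gamma)\le2\,\mathbb E|N-\hat U|^2=O(\varepsilon).$$
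Talagrand's inequality, applied conditionally on $M$, and (28) give $W_2^2(P_X,P_M*\gamma)\le196\varepsilon$. The triangle inequality proves (c). ∎

## 7. Consequences and sharpness

**Proof of Theorem 1.** The left side is at most $4$, so we may assume $\kappa<1/128$. The map $\pi$ of Theorem 2 is then invertible. By Theorem 3(b),
$$\inf_m\big\|\sqrt{f_{\pi X}}-\sqrt{\phi_m}\big\|_2^2\le2\big(1-e^{-50\delta(\pi X,Z)}\big)\le100\,\delta(\pi X,Z),$$
and likewise for $Y$. Add the two bounds and use Theorem 2. Hellinger distance is invariant under invertible linear maps, so the result follows with $\Sigma=(\pi^T\pi)^{-1}$. ∎

**Proof of Corollary 4.** The lower bound is (29). For the upper bound, $\kappa=2\delta(X,Y)<1/128$. Apply Theorems 2 and 3(a) with the same $\Sigma$. ∎

**Proof of Corollary 5.** Let $X\sim\mu$. Finite relative Fisher information implies finite entropy and finite second moment, so $X$ is admissible. Integration by parts gives $\delta_{LS}(\mu)=\frac12(\operatorname{tr}J(X)-d)+g(0)$. Since $J_t\preceq J(X)$, formula (14) gives $k'(0+)\le\delta_{LS}(\mu)$. By concavity,
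$$\delta(X,Z)=k(\tfrac12)\le\tfrac12\delta_{LS}(\mu).$$
Now apply Theorem 3(b) and (c). ∎

**Weak polynomial Freiman–Ruzsa.** Let $X,Y$ now be independent and finitely supported in $\mathbb R^d$, and put $\Delta=H(X+Y)-\frac12H(X)-\frac12H(Y)$. We claim there is a subspace $V$ with
$$\dim V\le256\Delta,\qquad H(X\bmod V)+H(Y\bmod V)\le1200\Delta. \tag{31}$$
In particular, if $|A+A|\le K|A|$, an affine subspace of dimension at most $256\log K$ contains at least $K^{-600}|A|$ points of $A$. Up to constants, this is the theorem of [16, 17], whose proof goes through Marton's conjecture over $\mathbb F_2$.

To prove (31), apply Theorem 2 with $\lambda=\frac12$ to $X+\eta Z$ and $Y+\eta Z'$. Their deficit tends to $\Delta$ as $\eta\to0$. We obtain orthogonal projections $\Pi_\eta$ and centred Gaussians $G_\eta$ on their ranges. Along a subsequence, $\Pi_\eta$ converges to a projection whose kernel $V$ has dimension at most $256\Delta$.

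Put $X'=\Pi_\eta(X+\eta Z)$. For any function $L$ of $X$,
$$\delta(X',G_\eta)=\mathbb E\,\delta(P_{X'|L},G_\eta)+I(L;X'+G_\eta)-\tfrac12I(L;X').$$
Taking $L=X$ shows that the Gaussian deficit $\delta(\eta\Pi_\eta Z,G_\eta)$ stays bounded. Hence $\operatorname{Cov}G_\eta=O(\eta^2)$. Next take $L=X\bmod V$. It can be recovered from $X'+G_\eta$ with error probability tending to zero. By Fano's inequality and the EPI,
$$\liminf\delta(X',G_\eta)\ge\tfrac12H(L).$$
The same holds for $Y$, and (31) follows.

**Sharpness.** In dimension one, take $X\sim\gamma_{0,1}$ and $Y\sim\gamma_{0,1+\tau}$ with $0<\tau\le1$. The left side of Theorem 1 is of order $\tau^2$, while $\delta_\lambda(X,Y)\le\lambda(1-\lambda)\tau^2/4$. So the exponent and the dependence on $\lambda$ are optimal.

For Theorem 2, take $X,Y$ uniform on $\{1,\dots,R\}^d$ in the argument for (31). Then $\Delta\le d\log2$, while $H(X\bmod V)\ge(d-\dim V)\log R$. For large $R$ and small $\eta$, all $d$ dimensions must therefore be removed, although $\kappa=O(d)$. So the linear bound on $d-n$ is also optimal.
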